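\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cro}{cr}

\begin{document}
\title{Promotion on Brownian Paths and the Scaling Limit of Webs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large-scale shape of a uniformly random irreducible $A_2$-web. For any coloring of its $N$ boundary vertices, the web has about $\frac{\sqrt3}{\pi}N\log N$ vertices, and its rescaled dual graph converges to a random closed disk that is flat away from infinitely many cone points. The main tool is a formula recovering a web from the promotion orbit of its tableau. For generalized oscillating tableaux with any number of parts, we show that promotion converges to a circle action preserving the law of the eigenvalues of a Hermitian Brownian bridge.
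\end{abstract}

\maketitle

\section{Introduction}

Recall from R. Patrias \cite{Pat} that a \textit{generalized oscillating tableau} of length $N$ with $n$ parts is a sequence $(\lambda^0=0,\lambda^1,\ldots,\lambda^N)$ of nonincreasing vectors in $\Z^n$, each obtained from the one before by raising or lowering one entry by 1. Its \textit{signature} records $\bullet$ for a raising step and $\circ$ for a lowering step. We call the tableau \textit{closed} if $\lambda^N=(m,\ldots,m)$, and we call a signature \textit{admissible} if it belongs to some closed tableau. For $n=3$, closed tableaux are in bijection with the irreducible $A_2$-webs of G. Kuperberg \cite{Kup,KK}, the planar graphs that form his basis of $\mathrm{SL}_3$ tensor invariants. Under this bijection, promotion is rotation \cite{PPR,Pat}.

In this paper, we describe what almost every web looks like. We measure the distance between two faces of a web $D$ by the least number of edges crossed by a path joining them, and we write $G(D)$ for the resulting metric space. For $\mathrm{SL}_2$, webs are noncrossing matchings, $G(D)$ is a plane tree, and the answer is the continuum random tree of D. Aldous \cite{Ald}. For $\mathrm{SL}_3$, the answer is a surface, which we now define.

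Let $\fa\subset\R^n$ be the hyperplane of vectors with sum zero, let $\alpha_i(\lambda)=\lambda_i-\lambda_{i+1}$, and let $C\subset\fa$ be the chamber where all $\alpha_i\geq0$. An \textit{excursion} is a continuous path $\gamma:[0,1]\to C$ with $\gamma(0)=\gamma(1)=0$. A closed tableau $T$ gives a piecewise linear excursion $\gamma_T$, whose value at $j/N$ is the projection of $\lambda^j$ to $\fa$. For any excursion, set
\begin{equation}\label{eq:delta}
\delta_\gamma(s,t)=\gamma_1(s)-\gamma_n(t)-\min\sum_{i=1}^{n-1}\alpha_i(\gamma(u_i)),
\end{equation}
where the minimum is over all weakly monotone sequences $(s,u_1,\ldots,u_{n-1},t)$. Consider continuous functions on $[0,1]$ modulo constants, with the norm $\osc f=\max f-\min f$. We define $\Delta(\gamma)$ to be the closure in this space of the set of finite maxima
\[s\longmapsto\max_j\big(\delta_\gamma(s,t_j)+c_j\big),\qquad t_j\in[0,1],\ c_j\in\R.\]
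For $n=2$, this is the real tree with contour function $\gamma_1-\gamma_2$.

Let $\Lambda$ be the random excursion formed by the ordered eigenvalues of a standard Brownian bridge in the space of traceless Hermitian $n\times n$ matrices, with inner product $\tr(AB)$. Let $K_m$ be the cone glued from $m$ sectors of angle $\pi/3$, where a sector with unit edge vectors $a,b$ carries the norm whose unit ball is the hexagon with vertices $\pm a,\pm b,\pm(a-b)$. Thus $K_6$ is a normed plane, the scaling limit of the triangular lattice. We can now state our main theorem.

\begin{theorem}\label{thm:main}
Let $n=3$. Take any sequence of admissible signatures of lengths $N\to\infty$, and let $D_N$ be a uniformly random irreducible web with the given signature.
\begin{enumerate}
\item The space $\sqrt{3/N}\cdot G(D_N)$ converges in distribution to $\Delta(\Lambda)$ in the Gromov--Hausdorff topology.
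\item Almost surely, $\Delta(\Lambda)$ is homeomorphic to a closed disk, and its boundary has Hausdorff dimension 2. Each interior point has a neighborhood isometric to a neighborhood of the apex of $K_6$ or of $K_8$. The points of the second kind are isolated in the interior and accumulate at every boundary point.
\item The number of vertices of $D_N$, divided by $N\log N$, converges in probability to $\sqrt3/\pi$.
\end{enumerate}
\end{theorem}

We call $\Delta(\Lambda)$ the \textit{Brownian diskoid}, after the name given to duals of webs in \cite{FKK}. By part (2), it is neither a tree nor the Brownian disk \cite{BM}, which has Hausdorff dimension 4. Its definition singles out the time 0, and its rotational symmetry comes from promotion. This part of the picture holds in every rank.

\begin{theorem}\label{thm:alln}
For each $n\geq2$, there is a continuous action $(p^r)_{r\in\R/\Z}$ of the circle on excursions with the following properties. Let $T_N$ be a uniformly random closed tableau with $n$ parts and any admissible signature of length $N\to\infty$, and let $a_N=\sqrt{N/n}$.
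\begin{enumerate}
\item The rescaled promotion orbit $(r,t)\mapsto a_N^{-1}\gamma_{p^{\lfloor rN\rfloor}(T_N)}(t)$ converges in distribution, in the uniform topology, to $(r,t)\mapsto (p^r\Lambda)(t)$.
\item Each $p^r$ preserves the law of $\Lambda$, and $\Delta(p^r\gamma)$ is isometric to $\Delta(\gamma)$.
\item The space $a_N^{-1}\Delta(\gamma_{T_N})$ converges in distribution to $\Delta(\Lambda)$, which almost surely has topological dimension $n-1$.
\end{enumerate}
\end{theorem}

Promotion and webs have mostly been studied algebraically. B. Fontaine and J. Kamnitzer \cite{FK} and B. Westbury \cite{Wes} proved cyclic sieving theorems, and Gaetz--Pechenik--Pfannerer--Striker--Swanson extended the correspondence between promotion and rotation to $\mathrm{SL}_4$ \cite{GPPSS1,GPPSS2}. We do not construct web bases here, and so we do not settle the conjectures of \cite{Pat} about them. The only earlier work we know on uniformly random irreducible webs is that of D. Kogan \cite{Kog}, who studies local face statistics using arc diagrams and walks in a wedge. To our knowledge, no global limit was known.

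Several of our ingredients have precedents. The space $\Delta(\gamma)$ is a tropical convex hull \cite{DS}, closely related to the directed tight spans of \cite{HK}. Our description of a web as such a hull is akin to a theorem of T. Akhmejanov about convex hulls in the affine building \cite{Akh}, and its proof is a local-to-global lattice argument in the spirit of \cite{HH}. The passage from crystals to Brownian motion is due to \cite{OY,BJ,BBO}. For walks with identically distributed steps, convergence to excursions in cones is known \cite{DW}; see also \cite{HRS}. The use of Moore's theorem for a pair of laminations follows J.-F. Le Gall and F. Paulin \cite{LP}, and the space it produces is an instance of V. Guirardel's core of two trees \cite{Gui}.

The paper is organized as follows. Section~\ref{sec:prelim} reviews promotion, webs, and arc diagrams. In Section~\ref{sec:hull}, we recover a web from its promotion orbit. Section~\ref{sec:brownian} proves Theorem~\ref{thm:alln} and part (1) of Theorem~\ref{thm:main}. Parts (2) and (3) are proved in Sections~\ref{sec:disk} and~\ref{sec:count}, and Section~\ref{sec:future} lists some open questions.

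\section{Preliminaries}\label{sec:prelim}

\subsection{Tableaux and Promotion}
A \textit{walk} with signature $\sigma$ is a piecewise linear path in $\fa$ starting at 0, whose $j$th step is the projection of some $e_i$ if $\sigma_j=\bullet$ and of some $-e_i$ if $\sigma_j=\circ$. Generalized oscillating tableaux correspond to walks that stay in $C$. Let $V_\sigma$ be the tensor product with a factor $\mathbb{C}^n$ for each $\bullet$ and its dual for each $\circ$, and let $m_\sigma(\lambda)$ be the multiplicity in $V_\sigma$ of the irreducible $\mathrm{SU}(n)$-module $V_\lambda$. Then $m_\sigma(\lambda)$ counts the walks in $C$ from 0 to $\lambda$. With $\lambda^*=(-\lambda_n,\ldots,-\lambda_1)$, the number $m_\sigma(\lambda^*)$ counts those from $\lambda$ to 0.

The \textit{promotion} $p(T)=(\mu^0,\ldots,\mu^N)$ of $T$ is given by $\mu^0=0$, $\mu^N=\lambda^N$, and
\[\mu^j=\text{the nonincreasing rearrangement of }\mu^{j-1}+\lambda^{j+1}-\lambda^j\qquad(0<j<N).\]
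This is a compact form of the growth rules in \cite{Pat}; see \cite{vL,GPPSS1}.

For a continuous path $f$ in $\fa$ with $f(0)=0$, the \textit{Pitman operators} are
\[(\cP_if)(t)=f(t)-\Big(\min_{u\leq t}\alpha_i(f(u))\Big)(e_i-e_{i+1}).\]
They are Lipschitz in the uniform norm and commute with scaling and with changes of time. We use the following known facts.
\begin{itemize}
\item[(P1)] The composite $\cP$ of the $\cP_i$ along a reduced word for the longest permutation does not depend on the word, and $\cP f$ stays in $C$ \cite{BBO}.
\item[(P2)] The map $\cP$ sends a walk to the highest weight element of its crystal. In particular, a walk in $C$ ending at $\lambda$ has $\dim V_\lambda$ preimages, and their endpoints are the weights of $V_\lambda$ \cite{Lit,BBO}.
\item[(P3)] If $B$ is a standard Brownian motion in $\fa$, then $\cP B$ is Brownian motion conditioned to stay in $C$. This is the eigenvalue process of a standard Brownian motion in traceless Hermitian matrices \cite{OY,BJ,BBO}.
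\end{itemize}

For an excursion $\gamma$ and $s\leq t$, let $d_\gamma(s,t)$ be the endpoint of the path obtained by applying $\cP$ to $\gamma-\gamma(s)$ on $[s,t]$. Set $d_\gamma(t,s)=d_\gamma(s,t)^*$. This is a continuous function of $(\gamma,s,t)$.

\begin{lemma}\label{lem:last}
The last coordinate of $d_\gamma(s,t)$ is $-\delta_\gamma(s,t)$.
\end{lemma}
\begin{proof}
By (P1), we may compute $\cP f$ by applying $\cP_1,\ldots,\cP_{n-1}$ in this order, followed by operators that fix the last coordinate. Hence
\[(\cP f)_n(t)=f_n(t)+\min_{u_1\leq\cdots\leq u_{n-1}\leq t}\sum_i\alpha_i(f(u_i)).\]
Substituting $f=\gamma-\gamma(s)$ gives the claim for $s\leq t$. Starting with $\cP_{n-1},\ldots,\cP_1$ instead gives $(\cP f)_1(t)=f_1(t)-\min\sum_i\alpha_i(f(u_i))$ over $u_{n-1}\leq\cdots\leq u_1\leq t$, which is the other case.
\end{proof}

The next lemma is also known \cite{vL,FK,GPPSS1}, and we recall the reason.

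\begin{lemma}\label{lem:orbit}
If $T$ is closed and $\gamma=\gamma_T$, then $\gamma_{p^i(T)}(j/N)=d_\gamma(i/N,(i+j)/N)$, with times read modulo 1. In particular, $p^N(T)=T$.
\end{lemma}
\begin{proof}
Suppose the first step of $T$ is $e_1$; the other case is symmetric. Then $\mu^j=\lambda^{j+1}-e_a$, where the row $a$ starts at 1 and advances each time that $\lambda^{j+1}_a=\lambda^{j+1}_{a+1}$. So the first $N-1$ steps of $p(T)$ come from deleting the first step of $T$ and applying $\cP_1,\ldots,\cP_{n-1}$. The result stays in $C$, so it is the highest weight element of its crystal. A crystal operator moves each suffix of a walk within the crystal of that suffix, and induction gives the formula for $i+j\leq N$.

The suffix of a closed walk that starts at $\lambda$ has highest weight $\lambda^*$, since $V_\lambda\otimes V_\mu$ has an invariant only for $\mu=\lambda^*$. Applying this to the last $j$ steps of $p^{i+j-N}(T)$ gives the formula for $i+j\geq N$.
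\end{proof}

\subsection{Webs}
A \textit{web} is a bipartite graph, with black and white vertices, embedded in a disk so that boundary vertices have degree 1 and interior vertices have degree 3. Unless stated otherwise, webs are \textit{irreducible}, meaning that every internal face has at least six sides. We number the boundary vertices $1,\ldots,N$, and their colors form the signature. Let $v_i$ be the boundary face between vertices $i$ and $i+1$, with indices modulo $N$. These faces need not be distinct.

\begin{theorem}[\cite{KK,PPR,Pat}]\label{thm:rotation}
The Khovanov--Kuperberg growth rules give a bijection between webs and closed tableaux with three parts and the same signature. Renumbering the boundary vertices so that vertex 2 comes first corresponds to promotion.
\end{theorem}

We write $\gamma_D$ for the excursion of the tableau of $D$. The dual graph $G(D)$ has one vertex for each face of $D$ and one edge for each edge of $D$, and $\dist$ is its graph distance. Each trivalent vertex of $D$ gives a \textit{triangle} of $G(D)$. Filling these in with unit equilateral triangles gives a simply connected complex whose links have no cycle shorter than 6, so the complex is CAT(0) \cite{FKK}.

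We call a web \textit{black} if all its boundary vertices are black. Set $x=\alpha_1\circ\gamma_D$ and $y=\alpha_2\circ\gamma_D$. In the coordinates $(x,y)$, the black steps are $(1,0)$, $(-1,1)$, $(0,-1)$, and the white steps are their negatives. As in \cite[Section 5]{Pat}, any web $D$ extends to a black web $D'$ by attaching a fork to each white boundary vertex. On the walk, this replaces each white step by two black steps:
\begin{equation}\label{eq:fork}
(0,1)\mapsto(1,0),(-1,1);\qquad(1,-1)\mapsto(1,0),(0,-1);\qquad(-1,0)\mapsto(-1,1),(0,-1).
\end{equation}
On $G(D)$, it glues a triangle to some boundary edges, which does not change the distances between old vertices.

\subsection{Arc diagrams}\label{sec:arcs}
Let $D$ be a black web. Identify $\R/\Z$ with the unit circle, place boundary vertex $i$ at $(i-\frac12)/N$, and call the point 0 the \textit{root}. Join each step that raises $x$, by a straight chord, to the first later step that returns $x$ to its former value. These chords are the \textit{$x$-arcs}, and \textit{$y$-arcs} are defined in the same way. Arcs of the same type are disjoint. An $x$-arc and a $y$-arc may cross, or may share an endpoint at a step $(-1,1)$. The \textit{inside} of an arc is the side away from the root.

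\begin{theorem}[J. Tymoczko \cite{Tym}]\label{thm:arcs}
The web $D$ is obtained from its arcs by pulling each shared endpoint into the disk, where it becomes a trivalent vertex joined to the boundary by a new edge, and by replacing each crossing with two trivalent vertices joined by a new edge. Each new edge separates the two corners that lie inside exactly one of the two arcs.
\end{theorem}

We may therefore identify the faces of $D$ with the closed convex \textit{cells} into which the arcs cut the disk. Let $x(v)$ and $y(v)$ count the $x$-arcs and $y$-arcs that have $v$ inside them, so that $v_i$ has coordinates $\gamma_D(i/N)$. Let $\ell(u,v)$ count the arcs separating $u$ from $v$.

The coloring of $D$ orients $G(D)$ so that $v_{i-1}\to v_i$ and every triangle is a directed cycle. By Theorem~\ref{thm:arcs}, $(x,y)$ changes along a directed edge by $(1,0)$, $(-1,1)$, or $(0,-1)$, and each triangle has one edge of each kind. We call edges of the last kind \textit{falling}. Let $\delta(u,v)$ be the least cost of a path from $u$ to $v$, where an edge costs $1/3$ forward and $2/3$ backward. Note that the orientation and $\delta$ do not depend on the choice of root, while the set of falling edges does.

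\begin{lemma}\label{lem:local}
Let $D$ be a black web.
\begin{enumerate}
\item We have $\ell/2\leq\dist\leq\ell$.
\item We have $\delta(v_0,v)=(x(v)+2y(v))/3$. Thus $\delta(v_0,\cdot)$ drops by $2/3$ along falling edges and rises by $1/3$ along all others.
\item At most one falling edge leaves a vertex $v$. If two distinct edges entering $v$ are not falling, then they lie in the two triangles containing a falling edge that leaves $v$.
\item A cell contained in the open disk has $2k$ sides for some $k\geq2$, and the corresponding face of $D$ has $2k+2$ sides.
\end{enumerate}
\end{lemma}
\begin{proof}
A generic segment between two cells crosses exactly the arcs separating them, and an edge of $G(D)$ crosses at most two arcs. This gives (1). The segment from the root to $v$ has cost $(x(v)+2y(v))/3$, and no step increases this function by more than its cost. This gives (2).

Call a side of $v$ \textit{upper} if $v$ is inside the arc containing that side. A cell has at most one upper $x$-side and at most one upper $y$-side. The upper sides form the part of the boundary of the convex set $v$ that is visible from the root. Hence a cell other than $v_0$ has an upper side, and if it has two, they meet at a corner.

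A falling edge leaves $v$ through its upper $y$-side. An edge entering $v$ that is not falling either crosses the upper $x$-side, or is dual to a new edge at an end of the upper $y$-side. If there are two such edges, then the upper $y$-side exists, and there is one at each of its ends. Each then forms a triangle with the falling edge. This proves (3).

In (4), the sides alternate between $x$-arcs and $y$-arcs. A corner gains a new edge when exactly one of its two sides is upper, and this happens at exactly two corners.
\end{proof}

\section{Webs are tropical hulls of promotion orbits}\label{sec:hull}

Let $D$ be a nonempty black web. For a face $v$, define the vector
\[\Phi(v)=\big(\delta(v_i,v)\big)_{0\leq i<N}.\]
The last coordinate of a point of $\fa$ is $-(x+2y)/3$. Applying Lemma~\ref{lem:local}(2) with root face $v_i$, and then Theorem~\ref{thm:rotation} and Lemmas~\ref{lem:orbit} and~\ref{lem:last}, we get
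\begin{equation}\label{eq:boundary}
\delta(v_i,v_j)=\delta_{\gamma_D}(i/N,j/N).
\end{equation}
So the vectors $\Phi(v_j)$ can be read from the promotion orbit. We show that they determine all the other faces, and all distances. Adding a number to a vector means adding it to every coordinate, and maxima are coordinatewise.

\begin{theorem}\label{thm:hull}
For all faces $u$ and $v$, we have $\dist(u,v)=\osc(\Phi(u)-\Phi(v))$. Modulo constants, the vectors $\Phi(v)$ are exactly the vectors
\[\max_j\big(\Phi(v_j)+c_j\big)\qquad\text{with }c_j+\delta(v_0,v_j)\in\Z\text{ for all }j.\]
\end{theorem}

\begin{example}
Let the tableau of $D$ have rows $123$, $456$, $789$. Then $G(D)$ is a triangle of side 3 with corners $v_0,v_3,v_6$ and one interior vertex $v$. We have
\begin{align*}
3\Phi(v_0)&=(0,2,4,6,5,4,3,2,1),\\
3\Phi(v_3)&=(3,2,1,0,2,4,6,5,4),\\
3\Phi(v_6)&=(6,5,4,3,2,1,0,2,4).
\end{align*}
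Their maximum is $(6,5,4,6,5,4,6,5,4)=3\Phi(v)+3$.
\end{example}

For an edge $e$ of $G(D)$, let $A(e)$ be the set of $i$ such that $e$ is falling when $v_i$ is the root face. The sets attached to the three edges of a triangle partition $\{0,\ldots,N-1\}$.

\begin{lemma}\label{lem:nonempty}
Every set $A(e)$ is nonempty.
\end{lemma}
\begin{proof}
Build a directed path $e=e_0,e_1,\ldots$ as follows. If the head of $e_j$ is an internal face, it has at least three outgoing edges, and we take $e_{j+1}$ to be one that shares no triangle with $e_j$.

We claim that $A(e_{j+1})\subseteq A(e_j)$. Suppose that, for some root, $e_{j+1}$ is falling and $e_j$ is not. Apply Lemma~\ref{lem:local}(3) to $e_j$ and to an incoming edge that shares a triangle with $e_{j+1}$. It shows that $e_j$ shares a triangle with $e_{j+1}$, a contradiction.

If the path repeated an edge, we would therefore have a directed cycle in which either all edges or no edges are falling for $v_0$. Both are excluded by Lemma~\ref{lem:local}(2). So the path reaches a boundary face $v_i$. Its last edge is falling for $v_i$, because $\delta(v_i,\cdot)$ is smallest at $v_i$. Hence $i\in A(e)$.
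\end{proof}

A \textit{state} is a pair $(v,c)$ with $c+\delta(v_0,v)\in\Z$, and its \textit{vector} is $\Phi(v)+c$. A \textit{move} along an edge $e:u\to v$ takes the state $(v,c)$ to the state $(u,c+\frac13)$. By Lemma~\ref{lem:local}(2), this adds the indicator vector of $A(e)$, which is nonzero by Lemma~\ref{lem:nonempty}.

Since $D$ is black, every edge lies in a triangle, and three moves around a triangle take $(v,c)$ to $(v,c+1)$. As $G(D)$ is connected, it follows that any two states can be reached by moves from a common state. In particular, their vectors differ by an integer vector.

\begin{lemma}\label{lem:join}
Given two states with vectors $f$ and $g$, there is a state with vector $\max(f,g)$ that can be reached from both.
\end{lemma}
\begin{proof}
First suppose that the two states come from $(v,c)$ by moves along distinct edges $e$ and $e'$. There are two cases.
\begin{itemize}
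\item Suppose that $e$ and $e'$ lie in the two triangles containing an edge $e'':v\to w$. This edge is unique, since no internal face has four sides. Both states move to $(w,c+\frac23)$, whose vector is $\Phi(v)+c$ plus the indicator of the complement of $A(e'')$. By Lemma~\ref{lem:local}(3), this complement is $A(e)\cup A(e')$.
\item Otherwise, Lemma~\ref{lem:local}(3) shows that $A(e)\cup A(e')$ contains every index. Both states reach $(v,c+1)$ by completing a triangle.
\end{itemize}
In either case, the lemma holds for these two states.

In general, consider only the states with vector at most $\max(f,g)$. Among these, every sequence of moves terminates, and we have just shown that moves are locally confluent. The two given states descend from a common state, so by Newman's diamond lemma they have a common descendant in this set. Its vector is at least $f$ and at least $g$, so it equals $\max(f,g)$.
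\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hull}]
By Lemma~\ref{lem:join}, each of the stated maxima is the vector of a state. Conversely, fix a state $(v,c)$ and an index $i$. Starting at $v$, follow outgoing edges that are not falling for $v_i$. Such an edge exists at every internal face, and $\delta(v_i,\cdot)$ increases along it, so after $k\geq0$ steps we reach some $v_j$. The vector of the state $(v_j,c-\frac k3)$ is at most $\Phi(v)+c$, with equality in coordinate $i$. Taking the maximum over $i$ proves the second assertion.

Moves strictly increase vectors. So Lemma~\ref{lem:join} also shows that a state is determined by its vector, and that if $f\leq g$, then the state of $g$ can be reached from the state of $f$. Suppose that $f\leq g\leq f+1$. Then the state of $g$ lies on a sequence of moves from some $(w,c)$ to $(w,c+1)$. This sequence has three moves, so the faces of $f$ and $g$ are equal or adjacent.

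Now let $m=\osc(\Phi(u)-\Phi(v))$, and choose states at $u$ and $v$ with vectors $f\leq g\leq f+m$. The vectors $\max(f,g-k)$ for $k=0,\ldots,m$ belong to states, and consecutive ones have equal or adjacent faces. Thus $\dist(u,v)\leq m$. The reverse inequality holds because a move changes a vector by an indicator vector.
\end{proof}

The advantage of this description is its stability.

\begin{corollary}\label{cor:stable}
For every $n$, the space $\Delta(\gamma)$ is compact, and $\gamma\mapsto\Delta(\gamma)$ is Lipschitz from the uniform distance to the Gromov--Hausdorff distance $d_{GH}$. For $n=3$, there is an absolute constant $K$ such that
\[d_{GH}\big(G(D),\Delta(\gamma_D)\big)\leq K\]
for every web $D$, of any signature.
\end{corollary}
\begin{proof}
The functions defining $\Delta(\gamma)$ are equicontinuous, which gives compactness. Using the same $t_j$ and $c_j$ for two excursions shows that $\Delta(\gamma)$ and $\Delta(\gamma')$ are within Hausdorff distance $2\|\delta_\gamma-\delta_{\gamma'}\|_\infty$. By \eqref{eq:delta}, this is $O(\|\gamma-\gamma'\|_\infty)$.

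Let $D$ be black. Moving $s$ or $t$ by at most $1/N$ changes $\delta_{\gamma_D}(s,t)$ by a bounded amount. With bounded error, we may therefore restrict $s$ and the $t_j$ to multiples of $1/N$, and round each $c_j$ as in Theorem~\ref{thm:hull}. By that theorem and \eqref{eq:boundary}, the resulting space is $G(D)$.

For general $D$, we have $d_{GH}(G(D),G(D'))\leq1$. By \eqref{eq:fork}, $\gamma_{D'}$ is within bounded distance of $\gamma_D$ after a change of time, and changes of time do not affect the isometry class of $\Delta$.
\end{proof}

\section{Promotion on Brownian paths}\label{sec:brownian}

In this section, $n\geq2$ is arbitrary and $d=n^2-1$. The \textit{free walk} with signature $\sigma$ is a uniformly random walk with that signature. Its steps are independent. For either color, they have mean 0 and covariance $1/n$ times the identity of $\fa$. So the free walk, divided by $a_N=\sqrt{N/n}$, converges to standard Brownian motion along any sequence of signatures.

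\subsection{Random closed tableaux}

\begin{lemma}\label{lem:laplace}
There is a constant $b_n>0$ such that, for signatures $\sigma$ of length $k\to\infty$,
\[I_\sigma(\lambda):=\frac{m_\sigma(\lambda)}{n^k\dim V_\lambda}=b_nk^{-d/2}\Big(e^{-n|\lambda|^2/2k}+o(1)\Big).\]
The error is uniform over $\sigma$ and over all $\lambda$ such that the center of $\mathrm{SU}(n)$ acts on $V_\lambda$ and $V_\sigma$ by the same character.
\end{lemma}
\begin{proof}
If $\sigma$ has $j$ black entries, then
\[I_\sigma(\lambda)=\int_{\mathrm{SU}(n)}\Big(\frac{\tr g}{n}\Big)^j\Big(\frac{\overline{\tr g}}{n}\Big)^{k-j}\,\frac{\overline{\chi_\lambda(g)}}{\dim V_\lambda}\,dg.\]
The last factor has modulus at most 1. The integrand is invariant under the center and is exponentially small outside any neighborhood of the center. Near the identity, write $g=\exp(i\sqrt{n/k}\,Y)$ with $Y$ traceless Hermitian. The product of the first two factors tends to $e^{-|Y|^2/2}$ locally uniformly, and it is bounded by $e^{-c|Y|^2}$ for some $c>0$.

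By the Kirillov character formula, the last factor is, up to an error $o(1)$ for bounded $Y$, the average of $\exp(-i\sqrt{n/k}\tr(Y\xi))$ over the matrices $\xi$ with spectrum $\lambda+\rho$. Here $\rho$ is the half-sum of the positive roots. The Gaussian integral over $Y$ gives a constant times $e^{-n|\lambda+\rho|^2/2k}$, and dropping $\rho$ changes this by $o(1)$.
\end{proof}

\begin{proposition}\label{prop:walk}
Let $T$ be a uniformly random closed tableau with admissible signature $\sigma$ of length $N$, and let $\gamma=\gamma_T$. The following hold uniformly in $\sigma$.
\begin{enumerate}
\item As $N\to\infty$, the path $\gamma/a_N$ converges in distribution to $\Lambda$.
\item We have $\E\max_{0\leq j\leq k}\big|\gamma(\frac{i+j}N)-\gamma(\frac iN)\big|^2=O(k)$ whenever $i+k\leq N$.
\item Fix $0<\varepsilon<\frac12$, and let $k=\lfloor\varepsilon N\rfloor$. The law of steps $k+1,\ldots,N-k$ has bounded density with respect to that of the free walk.
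\end{enumerate}
\end{proposition}
\begin{proof}
Write $\sigma=\sigma'\sigma''$, where $\sigma'$ has length $k$. A given walk in $C$ with signature $\sigma'$ and endpoint $\lambda$ begins $T$ with probability $m_{\sigma''}(\lambda^*)/m_\sigma(0)$. By (P2), it is the image of the free walk under $\cP$ with probability $n^{-k}\dim V_\lambda$. If $k/N\to t<1$, then Lemma~\ref{lem:laplace} shows that the ratio of these probabilities is
\begin{equation}\label{eq:density}
\frac{I_{\sigma''}(\lambda^*)}{I_\sigma(0)}=(1-t)^{-d/2}\exp\Big(-\frac{|\lambda/a_N|^2}{2(1-t)}\Big)+o(1).
\end{equation}
The main term is the density, up to time $t$, of the matrix Brownian bridge with respect to matrix Brownian motion. Since $\cP$ is continuous, (P3) gives convergence to $\Lambda$ on $[0,t]$. The reversal of $\gamma$ is again a uniformly random closed walk, so the same statement shows that $\gamma/a_N$ is small on $[t,1]$ with high probability when $t$ is near 1. This proves (1).

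For (2), we may assume $k\leq N/2$. By (P2) and Lemma~\ref{lem:orbit}, the increment in question is a weight of the module with highest weight $\gamma_{p^i(T)}(j/N)$, so its norm is at most the norm of that highest weight. The tableau $p^i(T)$ is uniform for the rotated signature. By \eqref{eq:density}, its first half has bounded density with respect to the image of the free walk under $\cP$. Now use the Lipschitz property of $\cP$ and Doob's inequality.

For (3), let $\sigma'$ and $\sigma''$ be the first and last $k$ entries of $\sigma$. A given list of middle steps with sum $\nu$ has at most $\sum_\mu m_{\sigma'}(\mu)\,m_{\sigma''}((\mu+\nu)^*)$ completions. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:laplace}, this is at most $\int|\tr g|^{2k}dg=O(n^{2k}k^{-d/2})$. Dividing by $m_\sigma(0)\sim b_nn^NN^{-d/2}$ gives the claim.
\end{proof}

Part (1) of Theorem~\ref{thm:main} follows at once from Proposition~\ref{prop:walk}(1) and Corollary~\ref{cor:stable}, since $\Delta$ commutes with scaling.

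By (P3), $\Lambda$ stays in the interior of $C$ on $(0,1)$, and its increments on a compact subinterval of $(0,1)$ are absolutely continuous with respect to those of Brownian motion in $\fa$. This has the following consequence.

\begin{lemma}\label{lem:pattern}
Let $U$ be a nonempty open set of paths $[0,1]\to\fa$ starting at 0. Almost surely, every open subinterval of $(0,1)$ contains an interval $[s,s+h]$ such that $u\mapsto(\Lambda(s+hu)-\Lambda(s))/\sqrt h$ lies in $U$.
\end{lemma}
\begin{proof}
Inside each rational interval, choose infinitely many disjoint subintervals. For Brownian motion, the corresponding events are independent and have the same positive probability.
\end{proof}

\subsection{The promotion flow}
We now prove Theorem~\ref{thm:alln}. The action is defined by
\[(p^r\gamma)(t)=d_\gamma(r,r+t),\]
with times read modulo 1.

\begin{proof}[Proof of Theorem~\ref{thm:alln}]
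Every excursion is a uniform limit of rescaled excursions of closed tableaux: follow it by a walk on a fine lattice, and insert pairs of steps $e_1,-e_1$ to adjust the timing. For tableaux and for multiples of $1/N$, Lemma~\ref{lem:orbit} shows that $d_\gamma$ is well defined modulo 1 and that
\[d_{p^r\gamma}(s,t)=d_\gamma(s+r,t+r).\]
By continuity, both statements hold for all excursions and times. So we have a continuous circle action. By Lemma~\ref{lem:last}, $p^r$ rotates both arguments of $\delta_\gamma$, so it preserves $\Delta(\gamma)$ up to isometry.

Part (1) now follows from Lemma~\ref{lem:orbit} and Proposition~\ref{prop:walk}(1). The tableau $p^{\lfloor rN\rfloor}(T_N)$ is itself uniform for its signature, so its limit $p^r\Lambda$ has the law of $\Lambda$. This completes (2). The convergence in (3) follows from Corollary~\ref{cor:stable}, and it remains to compute the dimension.

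For $\beta>0$, let $g(t)$ be the $n\times n$ matrix solving
\[g(0)=I,\qquad g'(t)=g(t)\sum_{i=1}^{n-1}e^{-\beta\alpha_i(\gamma(t))}E_{i,i+1}.\]
The kernel $M(s,t)=(g(s)^{-1}g(t))_{1n}$ has rank at most $n$. Up to sign, it is the integral of $\exp(-\beta\sum_i\alpha_i(\gamma(u_i)))$ over the monotone sequences in \eqref{eq:delta}. Hence, for $s\neq t$,
\[\lim_{\beta\to\infty}\beta^{-1}\log|M(s,t)|=\delta_\gamma(s,t)-\gamma_1(s)+\gamma_n(t).\]
Take disjoint finite sets of times $\{s_i\}$ and $\{t_j\}$. All minors of size $n+1$ of $(M(s_i,t_j))$ vanish. Therefore, in each square submatrix of size $n+1$ of $(\delta_\gamma(s_i,t_j))$, the largest sum along a permutation is attained at least twice. In other words, this matrix has tropical rank at most $n$. By \cite{DSS}, the max-plus span $Q$ of its columns, modulo constants, is a polyhedral complex of dimension at most $n-1$.

For $f\in\Delta(\gamma)$, put
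\[\hat f=\max_j\Big(\delta_\gamma(\cdot,t_j)+\min_s\big(f(s)-\delta_\gamma(s,t_j)\big)\Big).\]
This is the largest function below $f$ in the max-plus span of the $\delta_\gamma(\cdot,t_j)$, so it is uniformly close to $f$ once the $t_j$ are dense enough. If the $s_i$ are also dense enough, then $f\mapsto(\hat f(s_i))_i$ is a continuous map to $Q$ with arbitrarily small fibers. Hence $\dim\Delta(\gamma)\leq n-1$.

For the lower bound, suppose that the increments of $\gamma$ between times $t_0<\cdots<t_{n-1}$ are the straight steps $e_1,\ldots,e_{n-1}$. Then $n\delta_\gamma(t_i,t_j)$ is the residue of $j-i$ in $\{0,\ldots,n-1\}$. So row $i$ of this matrix has a strict maximum in column $i-1$ modulo $n$. This condition is open, is invariant under scaling, and depends only on the increments on $[t_0,t_{n-1}]$. By Lemma~\ref{lem:pattern}, it holds almost surely for $\Lambda$ at some times $t_i$. For small $c_j$, the value of $\max_j(\delta_\Lambda(\cdot,t_j)+c_j)$ at $t_i$ then determines $c_{i-1}$. Thus $\Delta(\Lambda)$ contains a cell of dimension $n-1$.
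\end{proof}

\section{The Brownian diskoid is a flat disk}\label{sec:disk}

From now on, $n=3$. By the Skorokhod representation theorem, we may choose black webs $D_N$ with $\gamma_{D_N}/a_N\to\Lambda$ almost surely. We study $\Delta(\Lambda)$ through their arc diagrams.

Write $x=\alpha_1\circ\Lambda$ and $y=\alpha_2\circ\Lambda$. The formula
\[d_x(s,t)=x(s)+x(t)-2\min_{[s,t]}x\qquad(s\leq t)\]
defines a pseudometric on the circle. We call its equivalence classes \textit{$x$-classes}. They are the points of a real tree $\mathcal T_x$. The $x$-arcs of $D_N$ cut the disk into closed \textit{$x$-regions}, which are the vertices of a finite tree. We use the same terms for $y$.

\begin{lemma}\label{lem:classes}
Almost surely, every class has at most three points, and an $x$-class and a $y$-class have at most one common point.
\end{lemma}
\begin{proof}
The root is a class by itself, so we may work with Brownian motion. A class with four points gives two local minima at the same height, which almost surely does not happen.

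If $s<t$ lie in the same $x$-class and the same $y$-class, then the path stays in the cone $\Lambda(s)+C$ during $[s,t]$. This cone has angle $\pi/3$, so a Brownian motion started within $r$ of its apex stays in it for a fixed positive time with probability $O(r^3)$. On a time grid of small mesh $h$, the path moves by at most $h^{2/5}$ between grid points. So the probability of such a pair with $t-s$ bounded below is at most $O(h^{-1}h^{6/5})+o(1)$, which tends to 0 with $h$.
\end{proof}

\subsection{Topology}

\begin{lemma}\label{lem:projection}
The convex hulls of the $x$-classes partition the closed disk, and the resulting map $\pi_x$ from the disk to $\mathcal T_x$ is continuous. Suppose that $\zeta_N\to\zeta$ and $\zeta'_N\to\zeta'$ lie in $x$-regions $R_N$ and $R_N'$ of $D_N$. Then every limit of points of $R_N$ on the circle lies in the class $\pi_x(\zeta)$. The number of $x$-arcs separating $R_N$ from $R_N'$, divided by $a_N$, tends to $d_x(\pi_x(\zeta),\pi_x(\zeta'))$.
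\end{lemma}
\begin{proof}
Up to a bounded error, the number of $x$-arcs separating two points of the circle is given by the formula for $d_x$ applied to $\alpha_1\circ\gamma_{D_N}$. Thus, along a subsequence, the part of $R_N$ on the circle converges to a subset of a single class. Since $R_N$ is the convex hull of that part, $\zeta$ lies in the hull of the class. In particular, the hulls cover the disk.

If $s<s'<t<t'$ and $d_x(s,t)=d_x(s',t')=0$, then all four points are equivalent. So the hulls of distinct classes are disjoint, and the class above does not depend on the subsequence. The graph of $\pi_x$ is closed because $d_x$ is continuous. The remaining statements follow.
\end{proof}

Let $Z\subset\mathcal T_x\times\mathcal T_y$ be the image of the disk under $\pi=(\pi_x,\pi_y)$. We say that cells $w_N$ of $D_N$ \textit{converge} to $z\in Z$ if the sets $\pi(w_N)$ shrink to $z$. By Lemma~\ref{lem:projection}, every point of $Z$ is such a limit, every sequence of cells has a convergent subsequence, and $\ell/a_N$ converges to $d_x+d_y$.

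Recall that $\ell/2\leq\dist\leq\ell$. By the Arzel\`a--Ascoli argument, we may pass to a subsequence along which $\dist/a_N$ converges to a metric on $Z$ lying between $(d_x+d_y)/2$ and $d_x+d_y$. We give $Z$ this metric. It is then the Gromov--Hausdorff limit of $G(D_N)/a_N$, so $Z$ is isometric to $\Delta(\Lambda)$ by Corollary~\ref{cor:stable}.

\begin{proposition}\label{prop:disk}
The space $Z$ is a closed disk. Its boundary is the image of the circle and has Hausdorff dimension 2.
\end{proposition}
\begin{proof}
Each fiber of $\pi$ is an intersection of two hulls, so it is compact and convex. These fibers, together with the points outside the disk, form an upper semicontinuous decomposition of the sphere into continua that do not separate it. Moore's theorem \cite{Moo} says that the quotient by such a decomposition is a sphere. By Lemma~\ref{lem:classes}, the circle maps to a Jordan curve in the quotient. The image of the exterior of the disk is connected, and it is open and closed in the complement of this curve, so it is one of the two complementary domains. Its complement $Z$ is a closed disk by the Schoenflies theorem.

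The boundary curve is H\"older continuous of every order less than $1/2$, because $\Lambda$ is. So its dimension is at most 2. The heights $(x,y)$ define a Lipschitz map from $Z$ to the plane that sends the boundary onto the range of $\Lambda$, which has dimension 2.
\end{proof}

\subsection{Cone points}

\begin{proposition}\label{prop:cones}
Every interior point of $Z$ has a neighborhood isometric to a neighborhood of the apex of $K_6$ or $K_8$. The points of the second kind are isolated in the interior and accumulate at every boundary point.
\end{proposition}
\begin{proof}
Let $z$ be an interior point, and let $w_N\to z$. For small $r$, the preimage under $\pi$ of the closed ball of radius $2r$ about $z$ is a compact subset of the open disk. For large $N$, it contains every cell within distance $ra_N$ of $w_N$, and we call these cells \textit{nearby}. Every arc bounding a nearby cell has Euclidean length at least some $\eta>0$.

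Call a nearby cell \textit{singular} if it has $2k\geq6$ sides. Its $x$-region is then bounded by at least $k$ arcs of length at least $\eta$. These cut off $k$ intervals of the circle with disjoint interiors, each of length at least $\eta$. The same holds for its $y$-region. So if singular cells converge to a point of $Z$, both classes of that point contain three points at least $\eta$ apart along the circle. There are only finitely many such classes, since hulls of the same type are disjoint and these hulls have area bounded below. After shrinking $r$, we may therefore assume that all singular cells converge to $z$.

Suppose that, for infinitely many $N$, there are two singular cells, or one with $k\geq4$. For $x$ or for $y$, we then have two regions with three long bounding arcs each, or one region with four. In the first case, discard from each region the arc facing the other, if it is one of the three. In both cases, we obtain four intervals of the circle with disjoint interiors and length at least $\eta$. In the limit, their endpoints give four points in one class of $z$, contrary to Lemma~\ref{lem:classes}.

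Along a subsequence, then, either there is no singular cell, or there is exactly one and it has $k=3$. In the latter case, we take it as $w_N$. By Lemma~\ref{lem:local}(4), $w_N$ has degree $m=6$ or $m=8$ in $G(D_N)$, and all other vertices within distance $ra_N/2$ are internal of degree 6. Geodesics in the CAT(0) complex are unique. Hence a ball about $w_N$ of radius proportional to $a_N$ is isomorphic to the corresponding ball in the union of $m$ sectors of the triangular lattice. Graph distances in a ball of one third the radius can be computed inside the larger ball. Rescaling gives a neighborhood of the apex of $K_m$. This proves the first assertion and the isolation of the cone points.

Now suppose that an $x$-class $\{s_1,s_2,s_3\}$ and a $y$-class $\{t_1,t_2,t_3\}$ satisfy
\[s_1<t_1<s_2<t_2<s_3<t_3.\]
Their hulls meet in a hexagon inside the open disk, which gives an interior point $z$. Choose a point in each of the three gaps of the $x$-class, and let $R_N$ be the median, in the finite tree, of $x$-regions containing these points. By Lemma~\ref{lem:projection}, $R_N$ converges to the given $x$-class, and the three arcs separating $R_N$ from the chosen points converge to the sides of the triangle $s_1s_2s_3$. Its other bounding arcs shrink to the vertices of this triangle. Doing the same for $y$ and intersecting the two regions gives cells with six sides converging to $z$. So $z$ is a point of the second kind.

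To produce such classes, take a path on a time interval for which, after adding constants, $x$ vanishes at $s_1,s_2,s_3$, is positive between them, and is negative outside them, while $y$ does the same at $t_1,t_2,t_3$. Every sufficiently close path has interlacing triples, found at the levels of its minima near $s_2$ and $t_2$. By Lemma~\ref{lem:pattern}, $\Lambda$ has such triples in every interval. The corresponding points of $Z$ approach the image of a time $t$ as the interval shrinks to $t$.
\end{proof}

Propositions~\ref{prop:disk} and~\ref{prop:cones} prove part (2) of Theorem~\ref{thm:main}.

\begin{remark}\label{rem:cubic}
Local isometries of $K_6$ are affine and preserve the hexagon. So the interior of $Z$ carries a flat structure whose holonomy consists of rotations. The holonomy around a cone point of angle $8\pi/3$ has order 3, and the disk is simply connected. Hence the local forms $dz^3$ can be glued. The interior of the Brownian diskoid is thus a Riemann surface with a holomorphic cubic differential that has infinitely many zeros, all simple.
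\end{remark}

\section{The number of vertices}\label{sec:count}

The definition of arcs in Section~\ref{sec:arcs} makes sense for any walk, with some steps left unmatched. For an interval $J$ of steps, let $\cro(J)$ count the pairs of an $x$-arc and a $y$-arc in $J$ whose endpoints strictly alternate. Each substitution in \eqref{eq:fork} creates at most one crossing. By Theorem~\ref{thm:arcs}, a web with $N$ boundary vertices therefore has
\begin{equation}\label{eq:vertices}
2\cro([1,N])+O(N)
\end{equation}
vertices.

Let $h(J)$ be the larger of the oscillations of $x$ and $y$ during $J$. If $J$ is cut into two intervals $J'$ and $J''$, then
\begin{equation}\label{eq:split}
0\leq\cro(J)-\cro(J')-\cro(J'')\leq4h(J)^2.
\end{equation}
Indeed, each pair counted by the difference includes an arc passing over the cut. There are at most $2h(J)$ such arcs, and each is crossed by at most $2h(J)$ arcs of $J$.

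We first treat the free walk. For steps of either color, the increment of $x$ is uniform on $\{-1,0,1\}$, and so is the increment of $y$.

\begin{lemma}\label{lem:hit}
For an infinite free walk, let $q(a)$ be the probability that $y$ drops by $a$ before $x$ drops by 1. Then $q(a)\sim\frac{3\sqrt3}{2\pi a}$ as $a\to\infty$, uniformly in the signature.
\end{lemma}
\begin{proof}
Start the walk at $(x,y)=(1,a)$. Fix a small $\varepsilon>0$, let $b=\lceil\varepsilon^3a\rceil$, and let $\tau$ be the first time that $x\in\{0,b\}$. Then $x_\tau=b$ with probability $1/b$, and $\E\tau=\frac32(b-1)$. By Doob's inequality, $y$ moves by $\varepsilon a$ or more up to time $\tau$ with probability at most $(b-1)/(\varepsilon a)^2\leq\varepsilon/a$.

Outside this event, if $x_\tau=b$, the walk is at angle $\frac{\sqrt3}{2}\varepsilon^3(1+O(\varepsilon)+o(1))$ from the wall $x=0$ of $C$. A Brownian motion started at angle $\theta$ from this wall hits the other wall first with probability $3\theta/\pi$, since the angle is harmonic. By Donsker's theorem,
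\[a\,q(a)=\frac ab\cdot\frac3\pi\cdot\frac{\sqrt3}2\,\varepsilon^3+O(\varepsilon)+o(1)=\frac{3\sqrt3}{2\pi}+O(\varepsilon)+o(1).\]
Now let $\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{lem:free}
For a free walk of length $L$, the number $\cro([1,L])$ has mean $(\frac{\sqrt3}{2\pi}+o(1))L\log L$ and standard deviation $O(L)$, uniformly in the signature.
\end{lemma}
\begin{proof}
Crossings in which the $y$-arc starts first correspond to pairs $(t,a)$ with $a\geq1$ such that:
\begin{itemize}
\item step $t$ raises $x$, and $y$ took the value $y_t-a$ at some earlier time;
\item after time $t$, $y$ drops by $a$ before $x$ drops by 1, and $x$ drops by 1 no later than time $L$.
\end{itemize}
These two events are independent. By Doob's inequality, they both occur with probability at most $q(a)\min(\frac13,O(L/a^2))$. By the reflection principle, they both occur with probability at least
\[\Big(\tfrac13-O(a/\sqrt t\,)\Big)\Big(q(a)-O(1/\sqrt{L-t}\,)\Big)\]
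when both factors are positive. This lower bound is $(\frac13-o(1))q(a)$ if $\log L\leq a\leq\sqrt L/\log L$ and both $t$ and $L-t$ exceed $L/\log L$. Summing the two bounds using Lemma~\ref{lem:hit}, we find that the expected number of these crossings is asymptotic to
\[L\cdot\frac13\cdot\frac{3\sqrt3}{2\pi}\cdot\log\sqrt L=\frac{\sqrt3}{4\pi}L\log L.\]
Exchanging $x$ and $y$ exchanges black and white steps, so the other crossings contribute the same amount.

For the standard deviation, halve $[1,L]$ repeatedly and write $\cro([1,L])$ as the sum of the differences in \eqref{eq:split}. The at most $2^j$ differences at depth $j$ are independent, and $\E\,h(J)^4=O(|J|^2)$. Their sum therefore has standard deviation $O(2^{-j/2}L)$. Summing over $j$ finishes the proof.
\end{proof}

We can now complete the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Consider the walk of $D_N$. By Proposition~\ref{prop:walk}(2), we have $\E\,h(J)^2=O(|J|)$. Repeated halving in \eqref{eq:split} then gives $\E\cro(J)=O(|J|\log N)$ for every interval $J$.

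Cut $[1,N]$ into two end intervals of length $\lfloor\varepsilon N\rfloor$ and a middle interval $J$. By the preceding bounds and \eqref{eq:split},
\[\E\,\big|\cro([1,N])-\cro(J)\big|=O(\varepsilon N\log N+N).\]
By Lemma~\ref{lem:free} and Proposition~\ref{prop:walk}(3), $\cro(J)/(N\log N)$ converges in probability to $(1-2\varepsilon)\frac{\sqrt3}{2\pi}$. Letting $\varepsilon\to0$ and using \eqref{eq:vertices} gives the result.
\end{proof}

This gives a sharp threshold for the size of the planar diagrams needed to express tensor invariants.

\begin{corollary}
Let $\sigma$ be admissible of length $N\to\infty$. Let $W_c$ be the subspace of $\mathrm{Inv}(V_\sigma)$ spanned by all planar webs, irreducible or not, with at most $cN\log N$ vertices. Then $\dim W_c/\dim\mathrm{Inv}(V_\sigma)$ tends to 0 if $c<\sqrt3/\pi$ and to 1 if $c>\sqrt3/\pi$.
\end{corollary}
\begin{proof}
Irreducible webs form a basis, and Kuperberg's reduction rules never increase the number of vertices \cite{Kup}. So $\dim W_c$ counts the irreducible webs with at most $cN\log N$ vertices.
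\end{proof}

\section{Future directions}\label{sec:future}

\subsection{The other rank 2 spiders}
Kuperberg's $B_2$- and $G_2$-webs are dual to nonpositively curved quadrangulations and triangulations \cite{Kup}. We have no analogue of Theorem~\ref{thm:hull} for them, but we expect a similar limit.

\begin{conjecture}
Uniformly random irreducible $B_2$- and $G_2$-webs with $N$ boundary points, all labeled by the smallest representation, converge after rescaling by $\sqrt N$ to random flat disks with cone points of angle $5\pi/2$ and $7\pi/3$, respectively.
\end{conjecture}

\subsection{Conformal structure}
It would be interesting to describe directly the law of the cubic differential in Remark~\ref{rem:cubic}. A Brownian excursion in a cone of angle $\pi/3$ also encodes the limit of bipolar-oriented maps, a Liouville quantum gravity sphere decorated by $\mathrm{SLE}_{12}$ \cite{KMSW}. There, the two trees are glued on opposite sides of the circle, while our arcs all lie on the same side. Theorem~\ref{thm:alln} gives a circle of symmetries of this excursion, and we do not know its meaning on the sphere.

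\subsection{sl$(n)$ webs}
For $n\geq4$, the space $\Delta(\gamma_T)$ is attached to a promotion orbit, but its limit has dimension $n-1$ and so is not planar. We do not know how $\Delta(\gamma_T)$ is related to the hourglass plabic graphs of \cite{GPPSS2} when $n=4$.

\begin{thebibliography}{99}

\bibitem{Akh} T. Akhmejanov, Non-elliptic webs and convex sets in the affine building, \emph{Doc. Math.} 25 (2020).

\bibitem{Ald} D. Aldous, The continuum random tree III, \emph{Ann. Probab.} 21 (1993).

\bibitem{BM} J. Bettinelli and G. Miermont, Compact Brownian surfaces I: Brownian disks, \emph{Probab. Theory Related Fields} 167 (2017).

\bibitem{BBO} P. Biane, P. Bougerol, and N. O'Connell, Littelmann paths and Brownian paths, \emph{Duke Math. J.} 130 (2005).

\bibitem{BJ} P. Bougerol and T. Jeulin, Paths in Weyl chambers and random matrices, \emph{Probab. Theory Related Fields} 124 (2002).

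\bibitem{DSS} M. Develin, F. Santos, and B. Sturmfels, On the rank of a tropical matrix, in \emph{Combinatorial and Computational Geometry}, MSRI Publ. 52 (2005).

\bibitem{DS} M. Develin and B. Sturmfels, Tropical convexity, \emph{Doc. Math.} 9 (2004).

\bibitem{DW} J. Duraj and V. Wachtel, Invariance principles for random walks in cones, \emph{Stochastic Process. Appl.} 130 (2020).

\bibitem{FK} B. Fontaine and J. Kamnitzer, Cyclic sieving, rotation, and geometric representation theory, \emph{Selecta Math.} 20 (2014).

\bibitem{FKK} B. Fontaine, J. Kamnitzer, and G. Kuperberg, Buildings, spiders, and geometric Satake, \emph{Compos. Math.} 149 (2013).

\bibitem{GPPSS1} C. Gaetz, O. Pechenik, S. Pfannerer, J. Striker, and J. Swanson, Promotion permutations for tableaux, \emph{Comb. Theory} 4 (2024).

\bibitem{GPPSS2} C. Gaetz, O. Pechenik, S. Pfannerer, J. Striker, and J. Swanson, Rotation-invariant web bases from hourglass plabic graphs, arXiv:2306.12501.

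\bibitem{Gui} V. Guirardel, C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres, \emph{Ann. Sci. \'Ecole Norm. Sup.} 38 (2005).

\bibitem{HH} T. Haettel and J. Huang, Lattices, Garside structures and weakly modular graphs, \emph{J. Algebra} (2024).

\bibitem{HK} H. Hirai and S. Koichi, On tight spans for directed distances, \emph{Ann. Comb.} 16 (2012).

\bibitem{HRS} C. Hoffman, D. Rizzolo, and E. Slivken, Scaling limits of permutations avoiding long decreasing sequences, preprint (2019).

\bibitem{KMSW} R. Kenyon, J. Miller, S. Sheffield, and D. Wilson, Bipolar orientations on planar maps and $\mathrm{SLE}_{12}$, \emph{Ann. Probab.} 47 (2019).

\bibitem{KK} M. Khovanov and G. Kuperberg, Web bases for sl(3) are not dual canonical, \emph{Pacific J. Math.} 188 (1999).

\bibitem{Kog} D. Kogan, preprint on face statistics of random reduced $\mathfrak{sl}_3$-webs (2025). Cited from memory; none of its results is used here.

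\bibitem{Kup} G. Kuperberg, Spiders for rank 2 Lie algebras, \emph{Comm. Math. Phys.} 180 (1996).

\bibitem{LP} J.-F. Le Gall and F. Paulin, Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere, \emph{Geom. Funct. Anal.} 18 (2008).

\bibitem{vL} M. van Leeuwen, An analogue of jeu de taquin for Littelmann's crystal paths, \emph{S\'em. Lothar. Combin.} 41 (1998).

\bibitem{Lit} P. Littelmann, Paths and root operators in representation theory, \emph{Ann. of Math.} 142 (1995).

\bibitem{Moo} R. L. Moore, Concerning upper semi-continuous collections of continua, \emph{Trans. Amer. Math. Soc.} 27 (1925).

\bibitem{OY} N. O'Connell and M. Yor, A representation for non-colliding random walks, \emph{Electron. Comm. Probab.} 7 (2002).

\bibitem{Pat} R. Patrias, Promotion on generalized oscillating tableaux and web rotation, \emph{J. Combin. Theory Ser. A} 161 (2019); arXiv:1709.04081.

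\bibitem{PPR} T. K. Petersen, P. Pylyavskyy, and B. Rhoades, Promotion and cyclic sieving via webs, \emph{J. Algebraic Combin.} 30 (2009).

\bibitem{Tym} J. Tymoczko, A simple bijection between standard $3\times n$ tableaux and irreducible webs for $\mathfrak{sl}_3$, \emph{J. Algebraic Combin.} 35 (2012).

\bibitem{Wes} B. Westbury, Invariant tensors and the cyclic sieving phenomenon, \emph{Electron. J. Combin.} 23 (2016).

\end{thebibliography}

\end{document}
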